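\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\bS}{\mathbb S^1}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bE}{\mathbb E}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\bt}{\mathbf t}

\begin{document}
\title{Conformal embedding of trees with a given degree sequence\\ and welding of their laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every finite plane tree has a canonical embedding in the complex plane, its true form, which is the preimage of a segment under a Shabat polynomial. We find all the scaling limits of this embedding for uniform plane trees with a given degree sequence and a positive proportion of leaves. The limit is a random compact set, obtained by conformally welding the looptree coded by a bridge with exchangeable increments. It is a dendrite when no degree is large, and each large degree opens up into a Jordan domain. We prove that the welding exists and is unique for every parameter set, and deduce the same for stable looptrees. This extends the theorem of Lin and Rohde on the Brownian tree. The main step is a H\"older estimate that is uniform over degree sequences.
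\end{abstract}

\section{Introduction}

Aldous gave two descriptions of a large uniform tree: as a metric space, the Brownian Continuum Random Tree (CRT) \cite{Ald93}, and as a lamination of the disk \cite{Ald94}. Both have since been extended to trees with prescribed degrees. The metric limits, called Inhomogeneous CRTs, were obtained in increasing generality by Broutin and Marckert \cite{BM}, Marzouk \cite{Mar1}, Berzunza Ojeda, Holmgren and Th\'evenin \cite{BHT} and Blanc-Renaudie \cite{BR}, and the laminations were treated in \cite{BHT}. A lamination tells us which points of the circle must be glued to recover the tree. For a finite tree this gluing can be performed by a conformal map, which gives the tree a canonical shape in the plane. In this work we determine what this shape looks like when the tree is large.

For $n\geq1$, let $\mathbf s_n=(N_i^n,i\ge0)$ be a degree sequence, that is, a sequence of non-negative integers such that $V_n:=\sum_iN^n_i=1+\sum_i iN_i^n<\infty$. Let $\bt_n$ be uniform among the rooted plane trees having $N_i^n$ vertices with $i$ children, for every $i$. We write $d^n(1)\ge d^n(2)\ge\cdots$ for the numbers of children in decreasing order, and $\sigma_n^2=\sum_i i(i-1)N_i^n$.

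\subsection{Scaling limits of true trees}

Let $\bt$ be a plane tree with $E\geq1$ edges. There is a polynomial $p$ of degree $2E$, with critical values in $\{0,1\}$, such that $p^{-1}([0,1])$ is an embedding of $\bt$ whose vertices are the zeros of $p$. Each edge contains one double root of $p-1$, which we call its \emph{midpoint}. This \emph{Shabat polynomial} is unique up to an affine change of variable \cite[Chapter 2]{LZ}. We require $p$ to be monic with zeros summing to $0$. This leaves only rotations by $2E$-th roots of unity, and we pick one uniformly at random. The set $\mathsf T=p^{-1}([0,1])$ is the \emph{true tree} of $\bt$.

Set $\D^*=\{|z|>1\}$. There is a conformal map $\phi:\D^*\to\{|p|>1\}$ such that
\[
p(\phi(z))=z^{2E},\qquad \phi(z)=z+O(1/z)\ \text{ as }z\to\infty .
\]
It extends continuously to the unit circle $\bS$, where it glues the two sides of each edge. The chords joining glued points form the lamination of $\bt$ studied in \cite{BHT}, up to a rotation and an error $O(1/E)$. We write $\mathsf T_n$ and $\phi_n$ when $\bt=\bt_n$.

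The question of the true form of a large random tree goes back to Biane \cite{Bia}; see also Barnes \cite{Bar}. There is no deterministic constraint on the answer, since Bishop \cite{Bis} showed that true trees approximate every continuum. Lin and Rohde \cite{Lin,LR} settled the case of uniform plane trees with $n$ edges: the Brownian lamination has a unique conformal welding, and the true trees converge to the resulting dendrite. Some deterministic families are treated in \cite{ILRS}. To our knowledge, no limit was known for trees with a given degree sequence, or for any model of random trees with large degrees.

\begin{theorem}\label{thm:conv}
Assume that, as $n\to\infty$:
\begin{enumerate}[label=\textup{(\textbf{A.\arabic*})}]
\item\label{A1} \textbf{Size.} $V_n\to\infty$;
\item\label{A2} \textbf{Hubs.} For every $i\ge1$, $d^n(i)/\sigma_n$ converges to a limit $\theta_i$;
\item\label{A3} \textbf{Leaves.} $\liminf N_0^n/V_n>0$.
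\end{enumerate}
Set $\theta_0=(1-\sum_{i\ge1}\theta_i^2)^{1/2}$ and $\theta=(\theta_0,\theta_1,\dots)$. Let $\phi_\theta$ be the random conformal map of Theorem \ref{thm:weld} below, and $\cK_\theta=\C\setminus\phi_\theta(\D^*)$. Then
\[
(\phi_n,\mathsf T_n)\xrightarrow{\ d\ }(\phi_\theta,\cK_\theta),
\]
for uniform convergence on $\overline{\D^*}$ and for the Hausdorff distance. If $\theta_1=0$, then $\cK_\theta$ is a dendrite. Otherwise its interior has one component for each $i\geq1$ with $\theta_i>0$, and these components are Jordan domains.
\end{theorem}

Assumption \ref{A2} always holds along a subsequence, so Theorem \ref{thm:conv} lists all possible limits under \ref{A1} and \ref{A3}. For example, $\theta_0=1$ gives the conformal Brownian tree and $\theta_1=1$ gives the closed unit disk. Assumption \ref{A3} is equivalent to $\limsup N_1^n/V_n<1$, which also appears in \cite[Proposition 1]{BHT}; we do not treat degree sequences for which it fails.

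There is no condition on $\theta$ and no tightness assumption. This contrasts with the metric theory, where the limit may be non-compact and Gromov--Hausdorff convergence requires additional hypotheses \cite{BHT,BR}. The reason is the following non-asymptotic estimate.

\begin{theorem}\label{thm:holder}
For every $\eta>0$ there are $\alpha\in(0,1)$ and $C<\infty$ with the following property. Let $\bt$ be uniform with any degree sequence having $V$ vertices and $N_0\ge\max(2,\eta V)$ leaves. Then there is a random variable $\cC$ with $\bE[\cC]\le C$ such that
\[
|\phi(z)-\phi(z')|\le \cC\,\big(|z-z'|+V^{-1}\big)^{\alpha},\qquad\text{for all } z,z'\in\bS .
\]
\end{theorem}

\subsection{Laminations and conformal welding}

We now describe the limit. Let $\theta_0\geq0$ and $\theta_1\ge\theta_2\ge\dots\ge0$ satisfy $\sum_{i\geq0}\theta_i^2=1$. The bridge with exchangeable increments (EI bridge) with parameter set $\theta$ is
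\[
X(t)=\theta_0B(t)+\sum_{i\ge1}\theta_i(\mathbf 1_{\{U_i\le t\}}-t),\qquad t\in[0,1],
\]
where $B$ is a Brownian bridge and the $U_i$ are independent and uniform on $[0,1]$, independent of $B$. We extend $X$ to $\R$ by periodicity and set $X^-(t)=X(t-)$. As $X$ has no negative jumps, $X^-$ is lower semicontinuous. For $s,t\in\R/\Z$, write $s\sim t$ if, possibly after exchanging them, they have representatives $s\le t\le s+1$ such that
\[
X^-(s)=X^-(t)=\min_{[s,t]}X^- .
\]
These are the identifications defining the looptree coded by $X$ \cite{CK,Mar2}. Each jump of $X$ gives a loop. If $\theta_i>0$, the point at position $y\in(0,1)$ on the $i$-th loop is visited at time
\[
T_i(y)=\inf\{t>U_i:X^-(t)\le X(U_i)-y\theta_i\}.
\]
For a function $g$ on $\bS$ we write $g[t]=g(e^{-2\pi \mathrm it})$.

\begin{definition}\label{def:weld}
A conformal welding of $X$ is a family $(\phi,(\psi_i)_{i\geq1,\theta_i>0})$ such that:
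\begin{enumerate}[label=\textup{(\textbf{W.\arabic*})}]
\item\label{W1} $\phi$ is continuous on $\overline{\D^*}$ and conformal on $\D^*$, with $\phi(z)=z+O(1/z)$, and $\phi[s]=\phi[t]$ if and only if $s\sim t$;
\item\label{W2} $\psi_i$ is continuous on $\overline\D$ and conformal on the unit disk $\D$, and $\psi_i[y]=\phi[T_i(y)]$ for $0<y<1$;
\item\label{W3} the sets $\psi_i(\D)$ are distinct, and they are all the bounded components of $\C\setminus\phi(\bS)$.
\end{enumerate}
\end{definition}

In words, we glue the circle along the looptree and sew a round disk into every loop.

\begin{theorem}\label{thm:weld}
For every $\theta$, almost surely, $X$ has exactly one conformal welding. Its first component $\phi_\theta$ is H\"older continuous, with an exponent that does not depend on $\theta$.
\end{theorem}

The disks cannot be dispensed with. In the tree coded by $X$, all the times $T_i(y)$ correspond to a single branching point, and Lemma \ref{lem:cap} shows that no conformal map can identify them. Thus the lamination of an Inhomogeneous CRT with a hub is never that of a conformal dendrite, although all the discrete laminations are.

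\begin{corollary}\label{cor:gw}
Let $\mu$ be an aperiodic offspring distribution with mean $1$ in the domain of attraction of a stable law of index $\beta\in(1,2]$. The spectrally positive $\beta$-stable bridge almost surely has a unique conformal welding. The true tree of a $\mu$-Galton--Watson tree conditioned to have $n$ vertices converges in distribution to the corresponding compact set.
\end{corollary}

For $\beta<2$, this gives a canonical conformal embedding of the stable looptree of Curien and Kortchemski \cite{CK}.

Our overall scheme is that of Astala, Jones, Kupiainen and Saksman \cite{AJKS} and of Lin and Rohde: a large deviation bound on the number of good scales gives H\"older continuity, and uniqueness follows from the removability theorem of Jones and Smirnov \cite{JS}. Here, however, there is neither scale invariance nor independence, and hubs of all sizes must be crossed. We reduce the goodness of a scale to two properties of a single path, the looptree distance to a point. We then control all scales at once with a supermartingale that exists for every degree sequence. The results of \cite{Lin,LR} are not used.

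\subsection{Organization of the paper}

Section \ref{sec:trees} introduces the paths and the looptree associated with a plane tree. In Section \ref{sec:reg} we prove Theorem \ref{thm:holder}. In Section \ref{sec:conv} we prove Theorems \ref{thm:conv} and \ref{thm:weld} and Corollary \ref{cor:gw}.

\paragraph{Notation.} Positive constants $c,C$ may change from line to line. They may depend on $\eta$ and on the parameters fixed in each statement, but not otherwise on the degree sequence.

\section{Plane trees, lemniscates and looptrees}\label{sec:trees}

Let $\bt$ be a rooted plane tree with $V$ vertices and $E=V-1$ edges. A vertex $v$ has $k_v$ children and $\deg v$ neighbours. Let $u(0),\dots,u(E)$ be the vertices in lexicographical order.

\paragraph{\L ukasiewicz path.} Set $W(i)=\sum_{j<i}(k_{u(j)}-1)$ for $0\le i\le V$, so that $W(E)=0$ and $W(V)=-1$. If $u(j)$ is the $l$-th of the $k$ children of $u(i)$, then $W(j)=W(i)+k-l$. Thus $W(i)$ counts the vertices that branch off to the right of the ancestral line of $u(i)$.

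We use the cyclic lemma: if $N$ integers, all at least $-1$, have sum $-z<0$, then exactly $z$ of their $N$ cyclic shifts have partial sums that stay above $-z$ until the last step. In particular, when $\bt$ is uniform with a given degree sequence, a uniform cyclic shift of $(k_{u(i)})_i$ is a uniform permutation of $(k_v)_v$.

\paragraph{Lemniscate.} Let $\Lambda=\{|p|=1\}$, with length element $|\mathrm d\arg p|/2\pi$. This is a graph whose nodes are the midpoints and whose arcs, of length $1$, correspond to the $2E$ corners of $\bt$. The set $\{|p|<1\}$ has one component $O_v$ for each vertex $v$, bounded by the cycle $\Lambda_v$ formed by the corners of $v$. A branch of $p^{1/\deg v}$ maps $O_v$ conformally onto $\D$. Its inverse $\psi_v$ extends continuously to $\overline\D$ and maps $\deg v$ equally spaced radii onto $\mathsf T\cap\overline{O_v}$. We choose the branch so that $\psi_v[l/\deg v]$ is the midpoint of the edge to the $l$-th child of $v$.

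The curve $t\mapsto\phi[t/2E]$ follows the contour of $\bt$ and covers $\Lambda$ at unit speed. The curve $t\mapsto\psi_v[t/\deg v]$ covers $\Lambda_v$ at unit speed. The normalisation of $\phi$ implies that $\Lambda\subset\{|w|\le2\}$ and that $|\phi(z)|\le4$ for $|z|\le2$ \cite[Chapter 1]{Pom}.

\paragraph{Looptree.} The \emph{closing corner} of a non-root vertex is its last corner in contour order. Contract all closing corners in $\Lambda$. We obtain a graph $\cL$ with $E$ edges and one cycle of length $k_v$ for each internal vertex $v$; this is the looptree used in \cite{Mar2}. Let $d$ be its distance, which we also view as a pseudo-distance on $\Lambda$.

For $1\le i\le E$, let $x_i\in\cL$ be the image of the midpoint of the edge from $u(i)$ to its parent. Set $x_0=x_E$ and extend the sequence with period $E$. The contour of $\bt$ projects onto the closed walk $x_0,x_1,\dots,x_E$, with pauses at the closing corners. The closing corner of $u(i)$ projects to $x_i$.

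Set $H(i)=d(x_0,x_i)$. The path $H$ has steps in $\{-1,0,1\}$. If $u(j)$ is the $l$-th of the $k$ children of $u(i)$, then
\begin{equation}\label{eq:rec}
H(j)=H(i)+\min(l,k-l).
\end{equation}

\begin{lemma}\label{lem:sym}
If $\bt$ is uniform with a given degree sequence, then the law of $(d(x_i,x_j))_{i,j\in\Z}$ is invariant under translations and under reflection of the indices.
\end{lemma}

\begin{proof}
Put $i,j\in\{1,\dots,E\}$ in the same block if $u(i)$ and $u(j)$ are siblings. This is a bijection between plane trees and non-crossing partitions \cite{DZ}, so we obtain a uniform non-crossing partition with given block sizes. View $i$ as the arc $[i-1,i]$ of $\R/E\Z$. Then $\cL$ is obtained by gluing the end of each arc to the start of the next arc of its block, in cyclic order. Both this rule and the law of the partition are invariant under rotations and reflections.
\end{proof}

\begin{lemma}\label{lem:dist}
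For $0\le i\le j\le E$, we have $H(i)\le W(i)$,
\[
d(x_i,x_j)\le W(i)+W(j)-2\min_{[i,j]}W\qquad\text{and}\qquad H(i)-H(j)\le W(i)-\min_{[i,j]}W .
\]
\end{lemma}

\begin{proof}
Going from the $l$-th of $k$ children to the parent along the right side of the cycle takes $k-l$ steps, which is the difference between the values of $W$. This proves the first bound, and the other two when $u(i)$ is an ancestor of $u(j)$. Otherwise, let $u(b)$ be the child of their last common ancestor that lies on the ancestral line of $u(j)$. Then $W(b)=\min_{[i,j]}W$. Following right sides of cycles gives $d(x_i,x_b)\le W(i)-W(b)$ and $d(x_b,x_j)\le W(j)-W(b)$. Finally, $H(j)\ge H(b)$.
\end{proof}

\section{Regularity of the conformal embedding}\label{sec:reg}

Throughout this section, $\bt$ is as in Theorem \ref{thm:holder} and $\sigma^2=\sum_vk_v(k_v-1)$. Since $\sum_v(k_v-1)_+=N_0-1$, we have $\sigma^2\ge N_0\geq\eta V$. Also $k_v\le2\sigma$ for every $v$. For $r\ge1$, define $m(r)$ by
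\[
\frac{V}{m(r)}=\sum_va_r(k_v),\qquad\text{where}\quad a_r(k)=\frac{(k-1)\min(k,r)}{r^2}\ge0 .
\]
One should think of $m(r)$ as the typical volume of a ball of radius $r$ in $\cL$. Directly from the definition,
\begin{equation}\label{eq:m}
1\le m(1)\le\frac{2V}{N_0}\le\frac2\eta,\qquad V\le m(\sigma)\le2V,\qquad \frac{r'}r\le\frac{m(r')}{m(r)}\le\Big(\frac{r'}r\Big)^2\quad\text{for }r\le r'.
\end{equation}
In particular, $m(r)\le2Vr/\sigma$ for $r\le\sigma$. Let $J=\lfloor\log_4\sigma\rfloor$ and $r_j=4^{J-j}$ for $0\le j\le J$.

In Section \ref{sec:good} we define good scales and deduce Theorem \ref{thm:holder} from two propositions. These are proved in Sections \ref{sec:energy} and \ref{sec:ld}.

\subsection{Good scales and proof of Theorem \ref{thm:holder}}\label{sec:good}

\begin{definition}
Let $K\ge1$. An integer $r\geq1$ is $K$-good if:
\begin{enumerate}[label=\textup{(\textbf{G.\arabic*})}]
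\item\label{G1} $\#\{0\le i\le E:H(i)<4r\}\le Km(r)$;
\item\label{G2} $|H(i)-H(i')|\le Kr\big((i'-i)/m(r)\big)^{1/4}$ whenever $0\le i<i'\le E$, $i'-i\le m(r)$ and $r\le H<4r$ on $[i,i']$.
\end{enumerate}
For an integer $1\le q\le J/2$, we say that $0$ is $(K,q)$-regular if at least $q/2$ of the scales $r_{q+1},\dots,r_{2q}$ are $K$-good. The same notion is defined for any $b\in\Z$ by replacing $H$ with $d(x_b,x_{b+\cdot})$.
\end{definition}

Let $B_q(b)\subset\Lambda$ be the preimage of the subgraph of $\cL$ induced by the vertices at distance at most $r_{2q}$ from $x_b$. It is a continuum.

\begin{proposition}\label{prop:energy}
For every $K$ there are $c,C>0$ such that, if $b$ is $(K,q)$-regular, then the Euclidean diameter of $B_q(b)$ is at most $Ce^{-cq}$.
\end{proposition}

\begin{proposition}\label{prop:ld}
For every $A>0$ there are $K,C$ such that, for all $1\le q\le J/2$, the probability that $0$ is not $(K,q)$-regular is at most $Ce^{-Aq}$.
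\end{proposition}

We also need a bound on the descents of a walk drawn without replacement.

\begin{lemma}\label{lem:desc}
Let $1\le r\le\sigma$ and $m=m(r)$. Let $\mathcal R$ be a set of at most $V/2$ vertices such that
\begin{equation}\label{eq:removed}
\sum_{v\in\mathcal R}(\min(k_v,r)-1)\le Vr/m .
\end{equation}
Let $S$ be the walk whose steps are the numbers $k_v-1$, $v\notin\mathcal R$, in uniform random order. Then, for $\ell,x\ge1$, with probability at least $1-C\ell e^{-cx}$,
\[
S(i)-S(i')\le xr\big((i'-i)/m\big)^{1/4}\qquad\text{for all times }i<i'\le\ell m\text{ with }i'-i\le m.
\]
\end{lemma}

\begin{proof}
Let $1/r\le\lambda\le\sqrt{2/\eta}$. We use $e^{-z}\le1-z+Cz^2$ for the vertices with $k_v\le r$, and $e^{-z}\le1$ for the others:
\[
\sum_{v\notin\mathcal R}\big(e^{-\lambda(k_v-1)}-1\big)\le-\lambda\sum_{v\notin\mathcal R,\,k_v\le r}(k_v-1)+C\lambda^2\sum_{k_v\le r}(k_v-1)^2 .
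\]
The last sum is at most $N_0+Vr^2/m\le3Vr^2/m$, by \eqref{eq:m}. Since $\sum_v(k_v-1)=-1$, we get from \eqref{eq:removed} that
\[
-\sum_{v\notin\mathcal R,\,k_v\le r}(k_v-1)=1+\sum_{k_v>r}(k_v-1)+\sum_{v\in\mathcal R,\,k_v\le r}(k_v-1)\le 4Vr/m .
\]
As $\lambda r\ge1$, the average of $e^{-\lambda(k_v-1)}$ over $v\notin\mathcal R$ is at most $1+C\lambda^2r^2/m$.

Hoeffding's inequality \cite[Theorem 4]{Hoe} says that the expectation of a convex function of a sum increases when sampling without replacement is changed into sampling with replacement. For $1\le h\le m$, take $\lambda=r^{-1}(m/h)^{1/2}$, which is in the allowed range by \eqref{eq:m}. Then $\bE[e^{\lambda(S(i)-S(i+h))}]\le C$, and so
\[
\bP\big(S(i)-S(i+h)>yr(h/m)^{1/4}\big)\le C\exp\big(-y(m/h)^{1/4}\big).
\]
Sum this over the powers of two $h\le m$ and the multiples $i\le\ell m$ of $h$. For $y\ge1$ the total is at most $C\ell e^{-y/2}$. Every integer interval is a disjoint union of dyadic intervals, at most two of each length, and the claim follows.
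\end{proof}

Let $\cD$ be the smallest constant such that
\begin{equation}\label{eq:D}
W(i)-W(i')\le\cD\,\sigma\big((i'-i)/V\big)^{1/4},\qquad0\le i<i'\le V .
\end{equation}
The cyclic lemma and Lemma \ref{lem:desc}, with $r=\sigma$ and $\mathcal R=\varnothing$, give $\bP(\cD>x)\le Ce^{-cx}$. Taking $i'=V$ shows that $1+\max W\le\cD\sigma$.

\begin{proof}[Proof of Theorem \ref{thm:holder}]
We prove at the same time that
\begin{equation}\label{eq:holderloop}
|y-y'|\le\cC\Big(\frac{1+d(y,y')}\sigma\Big)^{\alpha},\qquad\text{for all }y,y'\in\Lambda .
\end{equation}
Take $K$ as in Proposition \ref{prop:ld} with $A=30$. For $1\le q\le J/2$, let $h_q=2^{-40q}V$, and let $\mathcal N_q$ be the set of multiples of $\lfloor h_q\rfloor+1$ in $[0,E]$. It has at most $2^{40q}+1$ elements. By Lemmas \ref{lem:sym} and \ref{lem:dist},
\[
\max_{0\le l\le h_q}d(x_b,x_{b+l})\overset d=\max_{0\le l\le h_q}H(E-l)\le\max_{0\le l\le h_q}W(E-l)\le\cD\sigma2^{-10q}.
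\]
Let $\mathcal G_q$ be the event that, for every $b\in\mathcal N_q$, the left-hand side is at most $\sigma2^{-9q}$ and $b$ is $(K,q)$-regular. Since $2^{40}<e^{29}$, a union bound gives $\bP(\mathcal G_q^c)\le Ce^{-q}$. Let $q^*\geq1$ be minimal such that $\mathcal G_q$ holds for all $q^*\le q\le J/2$. Then $\bE[e^{q^*/2}]\le C$.

Note that $\sigma2^{-9q}\le r_{2q}/4$. So on $\mathcal G_q$, two points with $d(y,y')+2\le r_{2q}/2$ lie in a common set $B_q(b)$ with $b\in\mathcal N_q$. Given $y$ and $y'$, let $q\le J/2$ be maximal with this property, with $q=0$ if there is none. Then $16^{-q}\le C(1+d(y,y'))/\sigma$. If $q\ge q^*$ we apply Proposition \ref{prop:energy}, and otherwise we use $|y-y'|\le4$. In both cases $|y-y'|\le Ce^{c(q^*-q)}$, and we may assume that $c\le1/2$. This proves \eqref{eq:holderloop} with $\cC=Ce^{cq^*}$.

Now let $y=\phi[s]$ and $y'=\phi[t]$. Let $q\le J/2$ be maximal such that $2E|s-t|\le h_q$, again with $q=0$ if there is none. If $q\ge q^*$, then $d(y,y')\le C(\sigma2^{-9q}+1)\le C\sigma16^{-q}$ by the definition of $\mathcal G_q$. As before, $|y-y'|\le Ce^{c(q^*-q)}$ in both cases. By the maximality of $q$, and because $\sigma^2\ge\eta V$, we have $2^{-40q}\le C(|s-t|+V^{-1})$. The theorem follows after decreasing $\alpha$.
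\end{proof}

\subsection{From good scales to small diameters}\label{sec:energy}

For a function $g$ on a circle parametrised by length, write $\Delta_hg=g(\cdot+h)-g$. By Douglas' formula \cite[Chapter 2]{Ahl}, the Dirichlet integral of the harmonic extension of $g$, to either side of the circle, is at most
\begin{equation}\label{eq:douglas}
C\int_0^\infty\|\Delta_hg\|_2^2\,\frac{\mathrm dh}{h^2}.
\end{equation}
A function $f$ on the vertices of $\cL$ extends linearly to the edges, and then lifts to $\Lambda$. We write $f^{\rm ext}$ for its values along the contour, which is a circle of length $2E$. We write $f^v$ for its restriction to $\Lambda_v$.

\begin{lemma}\label{lem:cutoff}
If $r$ is $K$-good, then there is a function $f:\cL\to[0,1]$, equal to $1$ at the vertices with $H\le r$, such that $f^{\rm ext}$ is supported on a set of length at most $2Km(r)$, and for all $h>0$,
\[
\|\Delta_hf^{\rm ext}\|_2^2\le Ch\min\Big(\frac h{m(r)},\frac{m(r)}h\Big)^{1/4},\qquad
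\sum_v\|\Delta_hf^v\|_2^2\le Ch\min\Big(\frac hr,\frac rh\Big).
\]
\end{lemma}

\begin{proof}
Write $m=m(r)$ and $I=\{j\in[0,E]:H(j)\ge3r\}$. Let $\bar H=\min(\max(H,r),2r)$. For $0\le i\le E$, set
\[
G(i)=\max_{j\in I}\ \min_{[i\wedge j,\,i\vee j]}\bar H,\qquad f(x_i)=2-G(i)/r ,
\]
with $G=r$ if $I$ is empty. If $x_i=x_{i'}$ with $i<i'$, then this vertex separates $x_0$ from the part of $\cL$ visited in between. Hence $H(i)=H(i')=\min_{[i,i']}H$, so $G(i)=G(i')$ and $f$ is well defined. Clearly $f=1$ where $H\le r$, and $f=0$ where $H\ge3r$. Counting closing and non-closing corners separately, \ref{G1} gives the bound on the support.

\emph{Modulus of continuity.} The difference $|G(i)-G(i')|$ is at most the oscillation of $\bar H$ on $[i,i']$. As $H$ has steps in $\{-1,0,1\}$, this oscillation is attained on a subinterval where $r\le H\le2r$. Therefore $f$ is $1/r$-Lipschitz, and \ref{G2} gives $|f(x_i)-f(x_{i'})|\le K((i'-i)/m)^{1/4}$. The contour moves in $\cL$ at speed at most $1$, so $\sup|\Delta_hf^{\rm ext}|\le C(h/m)^{1/4}$ for all real $h>0$.

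\emph{Total variation.} Between two consecutive elements of $I$, the function $G$ is the maximum of a non-increasing and a non-decreasing function. So $f$ has variation at most $2$ there, and it vanishes unless $H$ goes below $2r$. Before the first element of $I$, and after the last one, $f$ is monotone. By \ref{G2}, each passage of $H$ from $3r$ down to $2r$ spends at least $m/K^4$ steps between these levels. By \ref{G1}, there are at most $K^5$ such passages. Hence the total variation of $f^{\rm ext}$ satisfies
\[
\mathrm{TV}(f^{\rm ext})=\sum_v\mathrm{TV}(f^v)\le2K^5+2 .
\]

\emph{Conclusion.} For any $g$, we have $\|\Delta_hg\|_2^2\le h\,\mathrm{TV}(g)\sup|\Delta_hg|$. This gives the bounds $Ch(h/m)^{1/4}$ and $Ch^2/r$. The bound on the support gives $\|\Delta_hf^{\rm ext}\|_2^2\le4Km$. Finally, each cycle of $\cL$ has at most $6r$ vertices with $H<3r$, so the support of $f^v$ has length at most $8r$. Since $|\Delta_hf^v|^2\le\mathrm{TV}(f^v)$, we obtain $\sum_v\|\Delta_hf^v\|_2^2\le16r\sum_v\mathrm{TV}(f^v)\le Cr$.
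\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
We may assume that $q$ is large. Lemma \ref{lem:cutoff} and its proof apply to any base point $x_b$. Let $f$ be the sum of the functions that it provides for the good scales among $r_{q+1},\dots,r_{2q}$. Then $f\ge q/2$ on $B_q(b)$. Set
\[
\omega(h)=\sum_{j=q+1}^{2q}\min\big(h/m(r_j),\,m(r_j)/h\big)^{1/8}.
\]
Since $m(r_{j-1})\ge4m(r_j)$, we have $\omega\le C$, and clearly $\int_0^\infty\omega(h)\,\mathrm dh/h=16q$. By Minkowski's inequality, $\|\Delta_hf^{\rm ext}\|_2^2\le Ch\,\omega(h)^2$. So \eqref{eq:douglas} is at most $Cq$ for $f^{\rm ext}$. The same argument, with $r_j$ in place of $m(r_j)$, bounds the sum over $v$ of \eqref{eq:douglas} for $f^v$ by $Cq$.

Let $F$ be the bounded harmonic extension of $f$ to $\C\setminus\Lambda$. It is continuous, and $\Lambda$ is a finite union of analytic arcs. By conformal invariance of the Dirichlet integral under $\phi$ and the $\psi_v$, we get $F\in W^{1,2}_{\rm loc}$ and $\int|\nabla F|^2\le Cq$.

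The mean of $f^{\rm ext}$ is at most $C\sum_jm(r_j)/V\le C4^{-q}$. By the Poisson formula, $F\le q/4$ on $\phi(\{|z|\ge2\})$, and hence on $\{|w|>4\}$. On the other hand, $F\ge q/2$ on the continuum $B_q(b)\subset\{|w|\le2\}$. A continuum of diameter $\delta$ in this disk has capacity at least $c/\log(C/\delta)$ relative to $\{|w|<4\}$, by Gr\"otzsch's theorem \cite[Chapter 4]{Ahl}. Therefore $cq^2/\log(C/\delta)\le Cq$, which is the claim.
\end{proof}

\subsection{Most scales are good}\label{sec:ld}

We now prove Proposition \ref{prop:ld}. We may assume that $q$ is large, depending on $A$ and $\eta$. By Lemma \ref{lem:sym}, $H(E-\cdot)$ has the same law as $H$. So it is enough to consider descents, that is, \ref{G2} without the absolute value. We show that, outside an event of probability $Ce^{-Aq}$, at most $q/4$ scales violate \ref{G1} or this one-sided version of \ref{G2}. Put
\[
R=r_q,\qquad r_*=r_{2q},\qquad t_0=\lfloor V/100\rfloor,\qquad L=A+10 .
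\]

\paragraph{Step 1: the exploration.} Give the vertices distinct labels, uniformly among vertices of equal degree, and reveal the tree one vertex at a time. A \emph{slot} is a position in the tree that is known to carry a vertex. It is \emph{open} until this vertex is revealed. Initially the only slot is that of the root. Filling a slot with a vertex $v$ opens $k_v$ new slots. The height $H(w)$ of a slot $w$ is known as soon as it is opened, by \eqref{eq:rec}.

We fill the slots in stages. The initial stage treats the slots of height less than $r_*$. Then, for $j=2q,\dots,q+1$, stage $j$ treats those with height in $[r_j,4r_j)$. All remaining slots are filled afterwards. Within a stage, we always fill the lexicographically first available slot. Heights do not decrease along ancestral lines, so stage $j$ reveals exactly the vertices $u(i)$ with $r_j\le H(i)<4r_j$, in increasing order of $i$.

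Let $w_t$ be the slot filled at step $t$, let $v_t$ be its vertex, and let $\cF_t=\sigma(v_1,\dots,v_t)$. The number of open slots is $Z_t=1+\sum_{s\le t}(k_{v_s}-1)$. Let $\tau_j$ be the first time at which no open slot has height less than $r_j$. Stage $j$ runs from time $\tau_j$ to time $\tau_{j-1}$.

The exploration is a bijection between labelled trees and the orderings $(v_t)$ for which $Z_t>0$ for all $t<V$. Thus, under the law $\bP$ of the tree, $Z$ is distributed as $1+W$, and $(v_t)$ is a cyclic shift of a uniform ordering. Let $\bQ$ be the law of a uniform ordering, with the exploration and $Z$ stopped when $Z$ hits $0$. By the cyclic lemma, for $t<V$,
\begin{equation}\label{eq:density}
\frac{\mathrm d\bP}{\mathrm d\bQ}\Big|_{\cF_t}=\frac{VZ_t}{V-t}.
\end{equation}
This is a $\bQ$-martingale with initial value $1$, and therefore
\begin{equation}\label{eq:survive}
\bQ\Big(\max_{t<V}Z_t\ge r_*\Big)\le1/r_* .
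\end{equation}

\paragraph{Step 2: few small vertices are used.} Call $v$ \emph{small} if $k_v\le4R$. Let $\mathcal T_t$ be the event that
\[
\sum_{s\le t,\ v_s\text{ small}}a_\rho(k_{v_s})\le\frac V{2m(\rho)}\qquad\text{for all }\rho\in[r_*,2R].
\]
We claim that $\bP(\mathcal T_{t_0}^c)\le Cq\exp(-c4^q)$. Since $a_\rho$ is non-increasing in $\rho$, and by \eqref{eq:m}, it suffices to prove the bound $V/(8m(\rho))$ for the $2q+2$ powers of two in this range.

Fix such a $\rho$ and set $\xi_v=\frac\rho{4R}a_\rho(k_v)\mathbf 1_{\{v\text{ small}\}}\in[0,1]$. Then $\sum_v\xi_v\le\Xi:=V\rho/(4Rm(\rho))$, and $\Xi\ge c4^q$ by \eqref{eq:m}. Under $\bP$, the first $t_0$ vertices lie in one of a bounded number of fixed cyclic intervals of length $2t_0$ of a uniform ordering. For each of these, Hoeffding's inequality bounds the expectation of $\exp(\sum\xi_v)$ by $(1+2\Xi/V)^{2t_0}\le e^{\Xi/25}$. So the sum exceeds $\Xi/8$ with probability at most $e^{-\Xi/12}$, which proves the claim.

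\paragraph{Step 3: a supermartingale.} For a small constant $\varepsilon\le1/4$, define
\[
\Phi_t=\sum_{w\text{ open at time }t}\frac1{H(w)+r_*},\qquad
M_t=\exp\Big(\varepsilon\Phi_t+\frac\varepsilon{32}\sum_{s\le t}\frac1{m(H(w_s)+r_*)}\Big).
\]
Let $\tau$ be the first time $t$ such that $t=\tau_q$, or $t=t_0$, or $\mathcal T_t$ fails, or $M_t\ge e^{Lq}$. We show that $M_{t\wedge\tau}$ is a $\bQ$-supermartingale.

Let $t<\tau$ and $\rho=H(w_{t+1})+r_*\in[r_*,2R]$. If the next vertex has $k$ children, then $\Phi$ increases by
\[
y(k)=-\frac1\rho+\sum_{l=1}^k\frac1{\rho+\min(l,k-l)} .
\]
Every denominator in the sum is at most $2\max(\rho,k)$, and $\sum_l\min(l,k-l)\ge k(k-1)/4$. Hence
\[
y(k)\le\frac{k-1}\rho-\frac{k(k-1)}{8\rho\max(\rho,k)}=\frac{k-1}\rho-\frac{a_\rho(k)}8 .
\]
For $k\ge1$ we also have $0\le y(k)\le2\log(1+k/2\rho)$. Considering the cases $k=0$, $1\le k\le\rho$ and $k>\rho$ separately, we find that
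\[
y(k)^2e^{y(k)_+/4}\le C\big(a_\rho(k)+\rho^{-2}\mathbf 1_{\{k=0\}}\big).
\]

Let $\mathcal U$ be the set of unused vertices, so that $\sum_{v\in\mathcal U}(k_v-1)=-Z_t$. We use $e^{\varepsilon y}\le1+\varepsilon y+\varepsilon^2y^2e^{y_+/4}$, together with $N_0/\rho^2\le2V/m(\rho)$. This gives
\[
\sum_{v\in\mathcal U}\big(e^{\varepsilon y(k_v)}-1\big)\le-\varepsilon\Big(\frac{Z_t}\rho+\frac18\sum_{v\in\mathcal U}a_\rho(k_v)\Big)+\frac{C\varepsilon^2V}{m(\rho)} .
\]
A used vertex that is not small has at most $2R\le k_v/2$ child slots of height less than $R$, and its other child slots are still open. As $a_\rho(k)\le k/\rho$, the term $Z_t/\rho$ is at least half the sum of $a_\rho(k_v)$ over such vertices. On $\mathcal T_t$, the bracket is therefore at least $V/(16m(\rho))$. For $\varepsilon$ small enough we conclude that
\[
\bE_\bQ\big[e^{\varepsilon(\Phi_{t+1}-\Phi_t)}\mid\cF_t\big]\le1-\frac\varepsilon{32m(\rho)},
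\]
as required. Since $M\ge1$ and $M_0-1\le1/r_*$, Markov's inequality for $M_\tau-1$ yields
\begin{equation}\label{eq:Mtail}
\bQ(M_\tau\ge e^{Lq})\le2e^{-Lq}/r_* .
\end{equation}

\paragraph{Step 4: volumes.} Suppose that $\mathcal T_{t_0}$ holds and that $M_\tau<e^{Lq}$. Then
\[
\sum_{s\le\tau}\frac1{m(H(w_s)+r_*)}\le CLq .
\]
In particular, $\tau\le CLq\,m(2R)\le CLq4^{-q}V<t_0$, so that $\tau=\tau_q$. By \eqref{eq:m}, for each $s$, the sum of $1/m(r_j)$ over the $j\le 2q$ with $4r_j>H(w_s)$ is at most $C/m(H(w_s)+r_*)$. Therefore
\[
\sum_{j=q+1}^{2q}\frac{\#\{i:H(i)<4r_j\}}{m(r_j)}\le CLq .
\]
So, for a suitable constant $K_1$, at most $q/8$ scales violate \ref{G1} with constant $K_1$.

\paragraph{Step 5: descents.} Let $K\geq K_1$. Let $D_j$ be the event that there are times $\tau_j\le t<t'\le\tau_{j-1}\wedge\tau$ such that
\[
t'-\tau_j\le K_1m(r_j),\qquad t'-t\le m(r_j),\qquad Z_t-Z_{t'}>Kr_j\big((t'-t)/m(r_j)\big)^{1/4}.
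\]
This event belongs to $\cF_{\tau_{j-1}\wedge\tau}$. If $r_j\le H<4r_j$ on $[i,i']$, then $u(i),\dots,u(i')$ are revealed consecutively during stage $j$. So the increments of $W$ on $[i,i']$ are increments of $Z$. By Lemma \ref{lem:dist}, the one-sided version of \ref{G2} holds at scale $r_j$ provided that $\tau=\tau_q$, that \ref{G1} holds with constant $K_1$, and that $D_j$ does not occur.

We check \eqref{eq:removed} at time $t=\tau_j$, on the event $\{\tau_j<\tau\}$. Each used vertex has at least $\min(k_v,R)$ child slots of height less than $2R$. Hence
\[
\sum_{s\le t}(\min(k_{v_s},r_j)-1)\le\#\{w\text{ open}:H(w)<2R\}\le3R\Phi_t\le3RLq/\varepsilon .
\]
For large $q$, this is less than $4^qR/2\le\sigma/2\le Vr_j/m(r_j)$. Lemma \ref{lem:desc} then gives
\[
\bQ(D_j\mid\cF_{\tau_j\wedge\tau})\le\delta:=CK_1e^{-cK}.
\]

Moreover, no $D_j$ can occur unless a slot of height at least $r_*$ is opened during the initial stage. By Lemma \ref{lem:dist}, at least $r_*$ slots branch off to the right of the ancestral line of such a slot. They are all open at that moment, because the stage proceeds in lexicographical order. So $Z$ reaches $r_*$ by time $\tau_{2q}\wedge\tau$. Choose $K$ such that $2\delta^{1/8}\le e^{-L}$. By \eqref{eq:survive} and successive conditioning,
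\begin{equation}\label{eq:Dtail}
\bQ\big(\#\{j:D_j\text{ occurs}\}\ge q/8\big)\le2^q\delta^{q/8}/r_*\le e^{-Lq}/r_* .
\end{equation}

\paragraph{Step 6: back to the tree.} Let $\mathcal B\in\cF_\tau$ be the union of the events in \eqref{eq:Mtail} and \eqref{eq:Dtail}. We apply \eqref{eq:density} at the stopping time $\tau\le V/2$, and recall that $\sigma/r_*\le4^{2q+1}$:
\[
\bP(\mathcal B)\le\bP(Z_\tau>e^q\sigma)+2e^q\sigma\,\bQ(\mathcal B)\le\bP(\cD>e^q)+Ce^q16^qe^{-Lq}\le Ce^{-Aq}.
\]
On $\mathcal T_{t_0}\setminus\mathcal B$, Steps 4 and 5 show that at most $q/4$ scales violate \ref{G1} or the one-sided version of \ref{G2}. Together with Step 2, this proves Proposition \ref{prop:ld}.\qed

\section{Convergence of the true trees and welding}\label{sec:conv}

In this section we show that every subsequential limit of $\phi_n$ comes from a conformal welding of $X$, and then that this welding is unique.

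\subsection{Subsequential limits}

Assume \ref{A1}--\ref{A3}; we drop the index $n$ from $V$, $E$, $\sigma$ and $W$. The normalisations of $p$ correspond to the $2E$ possible starting points $\phi_n(1)$ of the contour. Let $U_0$ be uniform on $[0,1]$ and independent of $\bt_n$, and start the contour after $\lfloor2EU_0\rfloor$ steps. Extend $u(\cdot)$ with period $V$, and extend $W$ by $W(i+V)=W(i)-1$. For $i\in\Z$, set
\[
u'(i)=u(\lfloor VU_0\rfloor+i),\qquad W'(i)=W(\lfloor VU_0\rfloor+i)-W(\lfloor VU_0\rfloor),\qquad Y_n(t)=W'(\lfloor Vt\rfloor)/\sigma .
\]
Let $z_n(i)\in\Lambda$ be the midpoint of the edge from $u'(i)$ to its parent. If $u'(i)$ is the root, we take the edge to its last child instead. Lemma \ref{lem:dist} gives
\begin{equation}\label{eq:distper}
d(z_n(i),z_n(j))\le W'(i)+W'(j)-2\min_{[i,j]}W',\qquad i\le j\le i+V .
\end{equation}
When the interval contains a copy of the root, this follows by passing through $x_0$ and using $H\le W$.

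The steps of $Y_n$ on $[0,1]$ are exchangeable, and $\sigma\to\infty$. By \ref{A2} and Kallenberg's theorem \cite[Theorem 2.2]{Kal}, $Y_n$ converges in distribution to $X$ for the Skorohod topology. By \cite{ABD} and \ref{A3}, the height of $\bt_n$ is $O(\sqrt V)$ in probability. By Theorem \ref{thm:holder}, the restrictions of $\phi_n$ to $\bS$ are tight for the uniform topology. The variables $\cC$ and $\cD$ are tight as well.

We pass to a subsequence and use Skorohod's representation theorem. We may then assume that, almost surely, $Y_n\to X$, the height is $o(V)$, the variables $\cC$ and $\cD$ stay bounded, and $\phi_n\to\phi$ uniformly on $\bS$. By the maximum principle, the last convergence is uniform on $\overline{\D^*}$. By Hurwitz's theorem, $\phi$ is conformal on $\D^*$, and $\phi(z)=z+O(1/z)$. It is H\"older continuous on $\bS$, and hence on $\overline{\D^*}$ by the Hardy--Littlewood theorem.

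\begin{proposition}\label{prop:limit}
Almost surely, $\phi$ is the first component of a conformal welding of $X$, the sets $\psi_i(\D)$ are Jordan domains, and $\mathsf T_n\to\C\setminus\phi(\D^*)$ for the Hausdorff distance.
\end{proposition}

We start with two properties of $X$.

\begin{lemma}\label{lem:down}
Almost surely, for every $i\geq1$ with $\theta_i>0$, we have $T_i(y)\to U_i$ as $y\downarrow0$.
\end{lemma}

\begin{proof}
We must show that $X$ goes below $X(U_i)$ immediately after $U_i$. For $0\le t<1$, we have $X(U_i+t)-X(U_i)=X'(t)-\theta_it$, where $X'$ is an EI bridge with the $i$-th term omitted. If $\theta_0>0$ or $\sum_j\theta_j=\infty$, then $X'$ has infinite variation. In that case $\liminf_{t\downarrow0}X'(t)/t=-\infty$ almost surely, by \cite{AUB}. Otherwise, the other jumps form a monotone pure jump function, which has derivative zero at the independent uniform point $U_i$. Then $X(U_i+t)-X(U_i)\sim-t\sum_{j\geq1}\theta_j$.
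\end{proof}

\begin{lemma}\label{lem:cap}
Almost surely, the following holds. Let $u\in\R$, let $I\subset(\min X^-,X(u))$ be a non-trivial interval, and set $T_x=\inf\{t>u:X^-(t)\le x\}$. If $g$ is conformal on $\D^*$ and continuous up to $\bS$, then $x\mapsto g[T_x]$ is not constant on $I$.
\end{lemma}

\begin{proof}
We have $X^-(T_x)=x$. Passing to the limit in \eqref{eq:D} gives $|x-x'|\le C|T_x-T_{x'}|^{1/4}$, with a random finite $C$. Shrinking $I$, we may assume that the times $T_x$ lie in a compact subset of $(u,u+1)$. The image of Lebesgue measure on $I$ under $x\mapsto e^{-2\pi\mathrm iT_x}$ then has finite logarithmic energy. So its support has positive capacity. By Beurling's theorem \cite[Chapter 9]{Pom}, a conformal map cannot be constant on a boundary set of positive capacity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
We fix a realisation; further extractions below may depend on it. Write $\Lambda_\infty=\phi(\bS)$.

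\emph{Step 1: equivalent times are glued.} Let $\lambda_n$ be Skorohod time changes, extended by $\lambda_n(t+1)=\lambda_n(t)+1$, and set $i_n(t)=\lceil V\lambda_n(t)\rceil-1$. Then $i_n(t)/V\to t$. Also $W'(i_n(t))/\sigma\to X^-(t)$, locally uniformly in $t$. The contour first visits the edge leading to $u(i)$ at step $2i-|u(i)|$, where $|u(i)|=o(V)$ is the generation of $u(i)$. Hence $z_n(i_n(t))\to\phi[t]$.

If $s\sim t$, then \eqref{eq:distper} gives $d(z_n(i_n(s)),z_n(i_n(t)))=o(\sigma)$. By \eqref{eq:holderloop}, $\phi[s]=\phi[t]$.

\emph{Step 2: the disks.} Let $\theta_i>0$ and $v_n=u'(i_n(U_i))$, so that $k_{v_n}/\sigma\to\theta_i$. By \eqref{eq:holderloop}, the maps $\psi_{v_n}$ are equicontinuous on $\bS$. After a diagonal extraction, they converge uniformly on $\overline\D$ to a map $\psi_i$, for each $i$.

Fix $y\in(0,1)$ and let $j_n=i_n(T_i(y))$. Both $W'(j_n)/\sigma$ and the minimum of $W'/\sigma$ on $(i_n(U_i),j_n]$ converge to $X(U_i)-y\theta_i$, which is larger than $X^-(U_i)$. So $u'(j_n)$ descends from a child of $v_n$, and the value of $W'$ at this child is that minimum. The rank $l_n$ of this child satisfies $l_n/k_{v_n}\to y$. By \eqref{eq:distper}, $d(\psi_{v_n}[l_n/\deg v_n],z_n(j_n))=o(\sigma)$. Thus \eqref{eq:holderloop} gives $\psi_i[y]=\phi[T_i(y)]$.

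By Lemma \ref{lem:cap}, $\psi_i$ is not constant, so it is conformal. This proves \ref{W2}. Each point of $\psi_i(\D)$ has a neighbourhood that is contained in $O_{v_n}$ for all large $n$. Therefore the sets $\psi_i(\D)$ are disjoint from each other and from $\phi(\overline{\D^*})$.

\emph{Step 3: Hausdorff convergence.} By \eqref{eq:holderloop}, the diameter of $O_v$ is at most $\cC((1+k_v)/\sigma)^\alpha$. For each $\epsilon>0$ and all large $n$, the vertices with $k_v>\epsilon\sigma$ are among finitely many of those of Step 2. Moreover, $\Lambda\to\Lambda_\infty$. It follows that
\[
\{|p|\le1\}=\bigcup_v\overline{O_v}\ \longrightarrow\ \cK:=\Lambda_\infty\cup\bigcup_i\psi_i(\D),
\]
and that $\cK$ is compact. The tree $\mathsf T_n$ is contained in $\{|p|\le1\}$ and meets every $O_v$. It also contains the images under $\psi_{v_n}$ of $\deg v_n\to\infty$ equally spaced radii. Hence $\mathsf T_n\to\cK$.

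A point $w\notin\cK$ belongs to $\phi_n(\D^*)$ for large $n$. So it belongs to $\phi(\overline{\D^*})\setminus\Lambda_\infty=\phi(\D^*)$. Together with Step 2, this shows that $\cK=\C\setminus\phi(\D^*)$ and proves \ref{W3}. This limit does not depend on the diagonal extraction.

\emph{Step 4: nothing else is glued.} Suppose that $\phi[s]=\phi[t]=w$ but $s\not\sim t$. Choose a minimiser $t_*$ of $X^-$ and representatives $t_*\le s<t<t_*+1$. The images under $\phi$ of the two rays ending at $s$ and $t$ form a Jordan curve through $w$ and $\infty$. This curve meets $\cK$ only at $w$. The sets $\phi[\,[s,t]\,]\setminus\{w\}$ and $\phi[\,[t,s+1]\,]\setminus\{w\}$ lie on opposite sides of it, and each $\psi_i(\D)$ lies on one side.

Let $\mu=\min_{[s,t]}X^-$. As $s\not\sim t$, there is $u\in\{s,t\}$ such that $X^-(u)>\mu$. For $x\in(\mu,X^-(u))$, set
\[
g=\sup\{t'<u:X^-(t')\le x\},\qquad T_x=\inf\{t'>u:X^-(t')\le x\}.
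\]
Then $t_*\le g<u<T_x\le t_*+1$ and $X^-(g)\le x\le X(g)$. The interval $[g,u]$ is contained in one of the two closed arcs with endpoints $s$ and $t$, and $T_x$ is in the other one. We claim that $\phi[T_x]=w$.

If $X^-(g)=x$, then $g\sim T_x$. By Step 1, $\phi[T_x]=\phi[g]$, and this point can only be $w$. Otherwise $g$ is a jump time, say $g=U_i$ after an integer translation. By Lemma \ref{lem:down}, we have $x<X(g)$, so $T_x=T_i(y)$ for some $y\in(0,1)$. The same lemma shows that $T_i(y')\in(g,u)$ for all small $y'$. If $\phi[T_x]\ne w$, then $\psi_i(\D)$ lies on the same side of the curve as its boundary point $\phi[T_x]$. This forces $\phi[T_i(y')]=w$ for all small $y'$, which contradicts Lemma \ref{lem:cap}.

So $\phi[T_x]=w$ for all $x\in(\mu,X^-(u))$. This contradicts Lemma \ref{lem:cap} again, and \ref{W1} is proved.

Finally, $\psi_i[0]=\phi[U_i]$ by Lemma \ref{lem:down}. The values of $X^-$ at the times $U_i$ and $T_i(y)$, $0<y<1$, are distinct. By \ref{W1}, $\psi_i$ is injective on $\bS$, and so $\psi_i(\D)$ is a Jordan domain.
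\end{proof}

\subsection{Uniqueness and proof of the main results}

We use the following theorem of Jones and Smirnov \cite{JS}. Let $\Omega$ be a simply connected domain of the Riemann sphere whose Riemann map is H\"older continuous. Then every homeomorphism of the sphere that is conformal off $\partial\Omega$ is a M\"obius transformation.

\begin{lemma}\label{lem:unique}
If $X$ has a conformal welding $(\phi,(\psi_i))$ with $\phi$ H\"older continuous, then it has no other conformal welding.
\end{lemma}

\begin{proof}
Let $(\tilde\phi,(\tilde\psi_i))$ be another one. By \ref{W1}--\ref{W3}, the relations $h\circ\phi=\tilde\phi$ and $h\circ\psi_i=\tilde\psi_i$ define a bijection $h$ of the sphere. It is continuous on the closure of $\phi(\D^*)$ and on the closure of each $\psi_i(\D)$.

The sets $\phi(\bS)$ and $\tilde\phi(\bS)$ are locally connected continua. So, for each $\epsilon>0$, only finitely many components of their complements have diameter larger than $\epsilon$ \cite[Chapter VI]{Why}. Consider a convergent sequence of points lying in distinct sets $\psi_i(\D)$. Replacing each point by a boundary point of its component changes neither the limit of the sequence nor the limit points of its image under $h$. It follows that $h$ is continuous, and therefore a homeomorphism.

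The map $h$ is conformal off $\phi(\bS)=\partial\phi(\D^*)$, so it is a M\"obius transformation. As $h(z)=z+O(1/z)$, it is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weld}]
Given $\theta$, consider the following degree sequence. Take one vertex with $\lfloor n\theta_i\rfloor$ children for each $i\geq1$ such that this number is at least $2$. Add $\lfloor n^2\theta_0^2/2\rfloor$ vertices with two children, and complete with leaves. Then $\sigma_n\sim n$, assumptions \ref{A1}--\ref{A3} hold, and more than half of the vertices are leaves. By Proposition \ref{prop:limit}, $X$ almost surely has a welding whose first component is H\"older continuous, with the exponent given by Theorem \ref{thm:holder} for $\eta=1/2$. By Lemma \ref{lem:unique}, it is the only one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Consider two subsequential limits in distribution of $(Y_n,\phi_n)$, possibly coming from different degree sequences with the same $\theta$. Couple them so that they have the same $X$ and are conditionally independent given $X$. By Proposition \ref{prop:limit} and Lemma \ref{lem:unique}, the two maps are almost surely equal. So $\phi_\theta$ is a measurable function of $X$. By Proposition \ref{prop:limit}, $(Y_n,\phi_n,\mathsf T_n)$ converges in distribution to $(X,\phi_\theta,\cK_\theta)$.

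The boundary of $\cK_\theta$ is $\phi_\theta(\bS)$, so its interior is the disjoint union of the Jordan domains $\psi_i(\D)$. If $\theta_1=0$, then $\cK_\theta=\phi_\theta(\bS)$ is a locally connected continuum with empty interior and connected complement. It contains no Jordan curve, and is therefore a dendrite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gw}]
Given its degree sequence, the conditioned tree is uniform. Its proportion of leaves converges in probability to $\mu(0)>0$ \cite[Theorem 7.11]{Jan}. Its uniformly shifted \L ukasiewicz path is a random walk bridge, which converges after rescaling to the stable bridge \cite[Section 4]{Duq}.

By \cite[Theorems 2.1 and 2.2]{Kal}, the stable bridge can be written as $\varsigma X$. Here $\varsigma>0$ is random, and $X$ is conditionally an EI bridge with a random parameter set $\theta$. Moreover, $(d^n(i)/\sigma_n)_{i\ge1}$ converges in distribution to $(\theta_i)_{i\geq1}$. By Skorohod's representation theorem, we may assume that \ref{A1}--\ref{A3} hold almost surely. We then apply Theorems \ref{thm:conv} and \ref{thm:weld} conditionally on the degree sequences. This concludes the proof, since multiplying $X$ by a positive constant does not affect Definition \ref{def:weld}.
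\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABD} L. Addario-Berry and S. Donderwinkel, Random trees have height $O(\sqrt n)$, \emph{Ann. Probab.} 52 (2024).
\bibitem{Ahl} L. Ahlfors, \emph{Conformal invariants}, McGraw-Hill, 1973.
\bibitem{Ald93} D. Aldous, The continuum random tree III, \emph{Ann. Probab.} 21 (1993).
\bibitem{Ald94} D. Aldous, Triangulating the circle, at random, \emph{Amer. Math. Monthly} 101 (1994).
\bibitem{AUB} O. Angtuncio Hern\'andez and G. Uribe Bravo, Dini derivatives and regularity for exchangeable increment processes, \emph{Trans. Amer. Math. Soc. Ser. B} 7 (2020).
\bibitem{AJKS} K. Astala, P. Jones, A. Kupiainen and E. Saksman, Random conformal weldings, \emph{Acta Math.} 207 (2011).
\bibitem{Bar} J. Barnes, \emph{Conformal welding of uniform random trees}, PhD thesis, University of Washington, 2014.
\bibitem{BHT} G. Berzunza Ojeda, C. Holmgren and P. Th\'evenin, Convergence of trees with a given degree sequence and of their associated laminations, arXiv:2111.07748.
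\bibitem{Bia} P. Biane, Shabat polynomials and harmonic measure, \emph{S\'eminaire de Probabilit\'es XLII}, Springer, 2009.
\bibitem{Bis} C. Bishop, True trees are dense, \emph{Invent. Math.} 197 (2014).
\bibitem{BR} A. Blanc-Renaudie, Limit of trees with fixed degree sequence, arXiv:2110.03378.
\bibitem{BM} N. Broutin and J.-F. Marckert, Asymptotics of trees with a prescribed degree sequence and applications, \emph{Random Structures Algorithms} 44 (2014).
\bibitem{CK} N. Curien and I. Kortchemski, Random stable looptrees, \emph{Electron. J. Probab.} 19 (2014).
\bibitem{DZ} N. Dershowitz and S. Zaks, Ordered trees and non-crossing partitions, \emph{Discrete Math.} 62 (1986).
\bibitem{Duq} T. Duquesne, A limit theorem for the contour process of conditioned Galton--Watson trees, \emph{Ann. Probab.} 31 (2003).
\bibitem{Hoe} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963).
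\bibitem{ILRS} O. Ivrii, P. Lin, S. Rohde and E. Sygal, Shapes of infinite conformally balanced trees, preprint, 2023.
\bibitem{Jan} S. Janson, Simply generated trees, conditioned Galton--Watson trees, random allocations and condensation, \emph{Probab. Surv.} 9 (2012).
\bibitem{JS} P. Jones and S. Smirnov, Removability theorems for Sobolev functions and quasiconformal maps, \emph{Ark. Mat.} 38 (2000).
\bibitem{Kal} O. Kallenberg, Canonical representations and convergence criteria for processes with interchangeable increments, \emph{Z. Wahrsch. Verw. Gebiete} 27 (1973).
\bibitem{LZ} S. Lando and A. Zvonkin, \emph{Graphs on surfaces and their applications}, Springer, 2004.
\bibitem{Lin} P. Lin, \emph{Conformal welding of dendrites}, PhD thesis, University of Washington, 2019.
\bibitem{LR} P. Lin and S. Rohde, Conformal welding of dendrites, preprint.
\bibitem{Mar1} C. Marzouk, On scaling limits of random trees and maps with a prescribed degree sequence, arXiv:1903.06138.
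\bibitem{Mar2} C. Marzouk, Scaling limits of random looptrees and bipartite plane maps with prescribed large faces, arXiv:2202.08666.
\bibitem{Pom} C. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.
\bibitem{Why} G. Whyburn, \emph{Analytic topology}, American Mathematical Society, 1942.
\end{thebibliography}
\end{document}
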